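\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsfonts,amsthm}
\title{\bf The Monge-Amp\`ere equation on the Wiener space\\ for arbitrary densities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\D{\mathbb{D}}
\def\Id{\hbox{\rm Id}}
\def\F{\mathcal{F}}
\def\L{\mathcal{L}}
\def\A{\mathcal{A}}
\def\Sub{\mathcal{S}}
\def\det{\textup{det}}
\def\Ent{\textup{Ent}}
\def\Dloc{\D_{2,{\rm loc}}^2}
\def\fin{\hfill$\square$\vskip 2mm}
\newcommand{\ra}{\rightarrow}
\newcommand{\ee}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\maketitle

\begin{abstract}
We prove the theorems of Brenier and McCann on the Wiener space for two arbitrary absolutely continuous probability measures. There is a unique monotone transport map between them. Its potential is locally in the Sobolev space $\D_2^2$ and solves the Monge-Amp\`ere equation, and its first two derivatives depend continuously on the densities in $L^1$. No convexity, smoothness, positivity or further integrability is assumed. The main tool is a dimension free Hessian estimate of Lusin type.
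\end{abstract}
\vskip 8mm

\quad Take two probability densities $e^{-V}$ and $e^{-W}$ with respect to the standard Gaussian measure $\gamma$ on $\R^d$; the functions $V$ and $W$ may take the value $+\infty$. By the theorems of Y. Brenier and R. McCann \cite{Brenier,McCann1,McCann2}, exactly one map $T(x)=x+\nabla\varphi(x)$ with $\varphi+\frac12|x|^2$ convex sends $e^{-V}\gamma$ to $e^{-W}\gamma$, and $e^{-V}\gamma$-almost everywhere
\begin{equation}\label{MA}
e^{-V}=e^{-W(T)}\,\Lambda(\varphi),\qquad
\Lambda(\varphi):=\det_2(\Id+\nabla^2\varphi)\,e^{\L\varphi-\frac12|\nabla\varphi|^2}.
\end{equation}
Here $\nabla^2\varphi$ is the Alexandrov Hessian, $\L=\Delta-\langle x,\nabla\rangle$, and $\det_2(\Id+A)=\det(\Id+A)\,e^{-{\rm Trace}\,A}$. Absolute continuity is the only hypothesis. We shall prove that this remains true on an abstract Wiener space $(X,H,\mu)$.

\vskip 2mm
\quad D. Feyel and A. S. \"Ust\"unel \cite{FU1} constructed $T$ on $X$ when the Wasserstein distance $W_2$ attached to the norm of $H$ is finite. They obtained subsolutions of \eqref{MA}, and pointed out the obstacle to an equality: the absolutely continuous part of the Hessian has no evident reason to be Hilbert-Schmidt, so that $\det_2$ might not exist. When one of the measures is $\mu$, the equation was later proved if the other density is log-concave \cite{FU2}, if it has finite entropy and an integrable logarithm \cite{BK1}, or if it has finite Fisher information \cite{BK2,Ustunel}. For two general measures, S. Fang and V. Nolot \cite{FN}, following A. V. Kolesnikov \cite{Kolesnikov}, showed that the condition $\nabla^2W\geq-\kappa\,\Id$ with $0\leq \kappa<1$ implies
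\begin{equation}\label{FN}
\frac{1-\kappa}{2}\int\|\nabla^2\varphi\|_{HS}^2\,e^{-V}d\gamma
\leq\int|\nabla V|^2e^{-V}d\gamma+\frac{2}{1-\kappa}\int\|\nabla^2W\|_{HS}^2\,e^{-W}d\gamma .
\end{equation}
They deduced \eqref{MA} on $X$ for $V\in\D_1^2(X)$ bounded and $W\in\D_2^2(X)$ bounded from below and satisfying this condition. The case of a log-concave source is treated in \cite{CD}. As far as we know, every earlier proof of \eqref{MA} on $X$ requires one of the measures to be $\mu$ or to satisfy a convexity hypothesis. For an arbitrary density, transport maps of the form $\Id+\xi$ with $\xi:X\ra H$ are known to exist \cite{BKM}, but they are triangular rather than monotone.

\vskip 2mm
\quad Put $c(x,y)=\frac12|x-y|_H^2$ if $x-y\in H$, and $c(x,y)=+\infty$ otherwise. A set $\Theta\subset\{c<+\infty\}$ is {\it cyclically monotone} if $\sum_i c(x_i,y_i)\leq\sum_i c(x_{i+1},y_i)$ for every finite cyclic family of points $(x_i,y_i)\in\Theta$. A probability measure $\Gamma$ on $X\times X$ is a {\it monotone coupling} if it is carried by such a Borel set. A Borel function $\varphi:X\ra\,]-\infty,+\infty]$ is a {\it potential} of $\Gamma$ if, for $\Gamma$-almost every $(x,y)$, we have $\varphi(x)<+\infty$, $y-x\in H$ and
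\begin{equation}\label{pot}
\varphi(x+h)\geq\varphi(x)+\langle y-x,h\rangle_H-\tfrac12|h|_H^2\quad\hbox{for all }h\in H.
\end{equation}
We use the customary localization of Malliavin calculus \cite{Nualart}. For $\nu\ll\mu$, we write $\varphi\in\Dloc(\nu)$ if there are $w_k\in\D_2^2(X)$ such that the sets $\{\varphi=w_k\}$ cover $X$ up to a $\nu$-null set. On $\{\varphi=w_k\}$, the quantities $\nabla\varphi$, $\nabla^2\varphi$, $\L\varphi$ are by definition those of $w_k$. Our main result is the following.

\begin{theorem}\label{thA}
Let $\nu_1=e^{-V}\mu$ and $\nu_2=e^{-W}\mu$ be any two absolutely continuous probability measures on $X$.

{\rm (i)} They have exactly one monotone coupling $\Gamma$. It is induced by an almost everywhere invertible map $T$. If $W_2(\nu_1,\nu_2)<+\infty$, it is the unique optimal coupling.

{\rm (ii)} $\Gamma$ has a potential, and every potential $\varphi$ belongs to $\Dloc(\nu_1)$. Moreover, $\nu_1$-almost everywhere, $T=\Id+\nabla\varphi$, the operator $\Id+\nabla^2\varphi$ is positive and invertible, and \eqref{MA} holds.

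{\rm (iii)} Conversely, let $\varphi\in\Dloc(\nu_1)$ solve \eqref{MA} $\nu_1$-almost everywhere with $T=\Id+\nabla\varphi$, and suppose that $(\Id,T)_\#\nu_1$ is monotone. Then $T$ is the map of {\rm (i)}.

{\rm (iv)} Let the probability measures $\nu_i^n\ll\mu$ converge to $\nu_i$ in total variation $(i=1,2)$, and let $\varphi_n$ be corresponding potentials. Then, in $\nu_1$-probability,
\begin{equation*}
|\nabla\varphi_n-\nabla\varphi|_H+\|\nabla^2\varphi_n-\nabla^2\varphi\|_{HS}+|\L\varphi_n-\L\varphi|\ra0 .
\end{equation*}
\end{theorem}

The regularity in (ii) characterizes the absolute continuity of the target (Theorem \ref{char}). It cannot be made global: already on $\R$, the map $T$ jumps when the support of the target has a gap. For the same reason, no bound on the distributional Hessian of the type \eqref{FN} is available here. Its place is taken by the next estimate, which is also of interest for $X=\R^d$. Set
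\begin{equation*}
\omega_i(r)=\sup\{\nu_i(A);\ \mu(A)\leq r\},\quad i=1,2,
\end{equation*}
so that $\omega_i(r)\ra0$ as $r\ra0$.

\begin{theorem}\label{thB}
Let $\varphi$ be a potential of a coupling of $\nu_1,\nu_2\ll\mu$. Let $0<a<L$ and $\ee>\omega_1(a/L)+\omega_2(e^{-a})$. Then there is $w\in\D_2^2(X)$ such that $\nu_1(\varphi\neq w)<\ee$ and, $\mu$-almost everywhere,
\begin{equation}\label{bounds}
|\nabla w|_H^2\leq2L,\quad \|\nabla^2w\|_{HS}\leq2L+1,\quad |\L w|\leq L,\quad \Id+\nabla^2w\geq e^{-L-1}\,\Id .
\end{equation}
Moreover $\Id+\nabla w$ is injective on a Borel set of full measure and sends $\Lambda(w)\mu$ to $\mu$.
\end{theorem}

If both densities are bounded by $\delta$, one can take $L=\frac{3\delta}{\ee}\log\frac{3\delta}{\ee}$. If both entropies are at most $E$, one can take $a=3(E+1)/\ee$ and $L=ae^a$, and this exponential growth is necessary. In a fixed dimension, Lusin approximation of convex functions is known, see \cite{ACH} and the references there. For smoother data, dimension free Lipschitz bounds on $T$ were recently obtained in \cite{Gwozdz}.

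\vskip 2mm
\quad The function $w$ is built in two steps inside the class of subsolutions $\Lambda(w)\geq e^{-a}$. We first approximate $\varphi$ from below by solving a transport problem with a reservoir, a device borrowed from optimal partial transport \cite{CM}. We then take the least majorant satisfying $\L w\leq L-a$, in the manner of the filling scheme of ergodic theory and of the Lewy-Stampacchia inequality. The second step does not leave the class of subsolutions, and the two inequalities together bound the Hessian.

\vskip 2mm
\quad Section 1 shows that monotone couplings have potentials, and compares two potentials. Section 2 is devoted to Theorem \ref{thB}. In section 3 we prove Theorem \ref{thA} and draw some consequences. Two elementary lemmas are placed in the appendix.

\section{Monotone couplings on the Wiener space}

\quad We fix an orthonormal basis $\{e_n\}\subset X^*$ of $H$ which separates the points of $X$. Let $\pi_nx=\sum_{j\leq n}e_j(x)e_j$, let $H_n$ be the range of $\pi_n$ and $\F_n$ the $\sigma$-field which it generates. Functions on $H_n$ are regarded as functions on $X$. The case $X=H=\R^d$ is included, with $\pi_n=\Id$ for $n\geq d$. The cost $c$ is the increasing limit of $c_n(x,y)=\frac12|\pi_nx-\pi_ny|^2$, so it is lower semicontinuous. We drop the index $H$ from norms and scalar products.

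\quad We denote by $P_s$ the Ornstein-Uhlenbeck semigroup. Its generator $\L$ has domain $\D_2^2(X)$ in $L^2(\mu)$. For $w\in\D_2^2(X)$, we have $\E(w|\F_n)\ra w$ in $\D_2^2(X)$ and
\begin{equation}\label{Ln}
\L_nw:=\sum_{j\leq n}\bigl(\partial_j^2w-e_j(x)\,\partial_jw\bigr)\ra\L w\quad\hbox{in }L^2(\mu).
\end{equation}
The gradient of a Sobolev function vanishes almost everywhere on its zero set. By \eqref{Ln}, the operators $\nabla$, $\nabla^2$ and $\L$ are therefore local, and the definition of $\Dloc(\nu)$ is consistent. For these facts see \cite{Nualart}.

\quad Talagrand's inequality $W_2^2(f\mu,\mu)\leq2\,\Ent_\mu(f)$, where $\Ent_\mu(f)=\int f\log f\,d\mu$, holds on $X$ \cite{FU1}. Applied to normalized indicators, it gives
\begin{equation}\label{conc}
\mu(A),\mu(B)\geq\delta\ \Longrightarrow\ |x-x'|\leq R(\delta):=2\sqrt{2\log(1/\delta)}\quad\hbox{for some }x\in A,\ x'\in B.
\end{equation}

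\quad Condition \eqref{pot} says that $x$ minimizes $\varphi+c(\cdot,y)$. The function $y\mapsto\inf_x\{\varphi(x)+c(x,y)\}$ is universally measurable. Replacing it by $-\infty$ on a set which is null for the second marginal, we see that $\varphi$ is a potential of $\Gamma$ if and only if there is a Borel function $\psi:X\ra[-\infty,+\infty[$ such that
\begin{equation}\label{defect}
D(x,y):=\varphi(x)+c(x,y)-\psi(y)\geq0\ \hbox{ on }X\times X,\qquad D=0\quad\Gamma\hbox{-a.e.}
\end{equation}
We call $D$ the {\it defect} of $\varphi$.

\begin{lemma}\label{grad}
Let $\varphi$ be a potential of a coupling $\Gamma$ whose first marginal is absolutely continuous, and let $w\in\D_1^2(X)$. Then $y=x+\nabla w(x)$ for $\Gamma$-almost every $(x,y)$ such that $\varphi(x)=w(x)$.
\end{lemma}

{\bf Proof.} Fix $j$, and take a version of $w$ which is locally absolutely continuous on almost every line parallel to $e_j$. Let $E=\{\varphi=w\}$. For almost every $x\in E$, the function $s\mapsto w(x+se_j)$ has derivative $\partial_jw(x)$ at $0$, and $0$ is a density point of $\{s;\ x+se_j\in E\}$. Take $h=se_j$ in \eqref{pot} and let $s\ra0$ from each side within this set. We obtain $\partial_jw(x)=\langle y-x,e_j\rangle$. \fin

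\quad For costs taking the value $+\infty$, a cyclically monotone coupling need not have a potential, nor be optimal \cite{AP}. Here Rockafellar's construction \cite{Rockafellar} gives a potential on each coset of $H$, but the cosets admit no measurable choice of base points. We shall use base points which are only asymptotically constant on cosets.

\begin{theorem}\label{rock}
A coupling $\Gamma$ with first marginal $\nu_1\ll\mu$ is monotone if and only if it has a potential.
\end{theorem}

{\bf Proof.} If \eqref{defect} holds, the set $\{D=0\}$ is cyclically monotone. Conversely, let $\Gamma$ be carried by a cyclically monotone set $\Theta$, which we may suppose $\sigma$-compact. Let $A_M$ be the set of $x$ such that $(x,y)\in\Theta$ for some $y$ with $|x-y|\leq M$, and let $A=\bigcup_MA_M$. For $z,x\in A$ with $x-z\in H$, set
\begin{equation*}
\ell(z,x)=\sup\Bigl\{\sum_{i=0}^k\bigl[c(x_i,y_i)-c(x_{i+1},y_i)\bigr];\ k\geq0,\ (x_i,y_i)\in\Theta,\ x_0=z,\ x_{k+1}=x\Bigr\}.
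\end{equation*}
The sets $\{\ell>r\}$ are analytic, so $\ell$ is universally measurable. With $\theta_M(r)=Mr+r^2/2$, we have
\begin{equation}\label{ell}
\ell(x,x)=0,\qquad \ell(z,x')\geq\ell(z,x)+\ell(x,x'),\qquad \ell(z,x)\geq-\theta_M(|x-z|)\ \hbox{ if }z\in A_M .
\end{equation}
The first relation is the cyclical monotonicity, the second follows by concatenating chains, and the third by taking $k=0$. In particular $\ell$ is finite.

\quad Fix $M_0$ with $\mu(A_{M_0})>0$. Under $\mu\otimes\mu$, the point $\pi_nz+x-\pi_nx$ has law $\mu$. Hence $F(\pi_nz+x-\pi_nx)\ra F(z)$ in $L^1(\mu\otimes\mu)$ for every $F\in L^1(\mu)$, since this is clear for cylindrical $F$. Take $F={\bf 1}_{A_{M_0}}$ and pass to a subsequence converging almost everywhere. By Fubini's theorem there are a point $z$ and a Borel set $\Omega\subset A$, with $\nu_1(\Omega)=1$, such that for every $x\in\Omega$
\begin{equation*}
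z_n(x):=\pi_nz+x-\pi_nx\in A_{M_0}\quad\hbox{for all large }n.
\end{equation*}
Let $\Omega_n=\{x\in\Omega;\ z_n(x)\in A_{M_0}\}$. Put $f_n(x)=\ell(z_n(x),x)$ on $\Omega_n$, and $f_n=0$ elsewhere. After removing a null set from $\Omega$, the $f_n$ are Borel. For $x,x'\in\Omega_n$ with $h=x'-x\in H$, we have $z_n(x')-z_n(x)=h-\pi_nh$, so \eqref{ell} gives
\begin{equation}\label{fn}
f_n(x')\geq f_n(x)+\ell(x,x')-\theta_{M_0}(|h-\pi_nh|).
\end{equation}

\quad Let $m_n$ be a median of $f_n$ under $\nu_1$. We claim that $\{f_n-m_n\}$ is tight under $\nu_1$. Given $\eta<1/4$, choose $M\geq M_0$ such that $B_n=\Omega_n\cap A_M$ has $\nu_1$-measure greater than $1-\eta$ for large $n$. Choose $\delta>0$ such that $\nu_1(E)\geq\eta$ implies $\mu(E)\geq\delta$, and put $r=2\theta_M(R(\delta))$. By \eqref{ell} and \eqref{fn}, $|f_n(x)-f_n(x')|\leq2\theta_M(|x-x'|)$ for $x,x'\in B_n$ with $x-x'\in H$. If we had $\nu_1(f_n>m_n+r)\geq2\eta$, the sets $B_n\cap\{f_n>m_n+r\}$ and $B_n\cap\{f_n\leq m_n\}$ would contradict \eqref{conc}. The lower tail is treated alike, and the claim follows.

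\quad Apply Lemma \ref{limit} to $f_n-m_n$. By \eqref{fn}, it provides a real Borel function $\varphi$ on a set $\Omega'\subset\Omega$ of full $\nu_1$-measure, such that $\varphi(x')\geq\varphi(x)+\ell(x,x')$ whenever $x,x'\in\Omega'$ and $x-x'\in H$. Extend $\varphi$ by $+\infty$. Since $\ell(x,x')\geq c(x,y)-c(x',y)$ for $(x,y)\in\Theta$, the function $\varphi$ is a potential of $\Gamma$. \fin

\begin{lemma}\label{compare}
Let $\Gamma,\Gamma'$ be couplings of $(\nu_1,\nu_2)$ and $(\nu_1',\nu_2')$, with potentials $\varphi,\varphi'$ and defects $D,D'$. Let $\delta=\|\nu_1-\nu_1'\|_{TV}+\|\nu_2-\nu_2'\|_{TV}$. Then for $r,\eta>0$,
\begin{equation*}
\Gamma(D'>\eta)\leq\nu_1(|\varphi|>r)+\nu_1(|\varphi'|>r)+C(r,\eta)\,\delta,
\end{equation*}
where $C(r,\eta)$ depends only on $r$ and $\eta$.
\end{lemma}

{\bf Proof.} Let $A$ be the set where $\varphi$ and $\varphi'$ are finite, and $B$ the set where $\psi$ and $\psi'$ are finite. Then $A\times B$ has measure at least $1-\delta$ for both $\Gamma$ and $\Gamma'$. Put $u=\varphi'-\varphi$ on $A$ and $v=\psi'-\psi$ on $B$, extend both by $0$, and let $k(x,y)=\arctan u(x)-\arctan v(y)$. On $A\times B$, the difference $u(x)-v(y)$ equals $D'\geq0$ $\Gamma$-a.e., and equals $-D\leq0$ $\Gamma'$-a.e. Hence $\int k\,d\Gamma'\leq4\delta$. The integral of $k$ depends only on the marginals, so $\int k\,d\Gamma\leq6\delta$ and $\int_{A\times B}k\,d\Gamma\leq10\delta$. On $A\times B$ we have $k\geq0$ $\Gamma$-a.e., and $k\geq\eta/(1+(2r+\eta)^2)$ where $|u|\leq2r$ and $D'>\eta$. Markov's inequality completes the proof. \fin

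\section{Hessian estimates without regularity}

\subsection{Subsolutions}

\quad For a symmetric Hilbert-Schmidt operator $A\geq-\Id$ with eigenvalues $\lambda_i$, let
\begin{equation*}
G(A)=-\log\det_2(\Id+A)=\sum_i\bigl(\lambda_i-\log(1+\lambda_i)\bigr)\in[0,+\infty].
\end{equation*}
Thus
\begin{equation}\label{logL}
\log\Lambda(w)=\L w-G(\nabla^2w)-\tfrac12|\nabla w|^2 .
\end{equation}
Fix $a>0$. We denote by $\Sub_a(\R^d)$ the set of functions $w:\R^d\ra\R$ such that $w+\frac12|x|^2$ is convex and $\Lambda(w)\geq e^{-a}$ almost everywhere, $\Lambda(w)$ being computed with the Alexandrov Hessian. Note that $\Sub_a(\R^m)\subset\Sub_a(\R^d)$ for $m\leq d$.

\begin{lemma}\label{subfin}
The set $\Sub_a(\R^d)$ is a closed subset of $L^2(\gamma)$. It is stable under the addition of constants, under the maximum of two functions, and under $P_s$. Each $w\in\Sub_a(\R^d)$ has variance at most $2a$, satisfies $P_sw-w\geq-as$, and $\E(w|\F_m)\in\Sub_a(\R^m)$ for $m\leq d$.
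\end{lemma}

{\bf Proof.} Let $w+\frac12|x|^2$ be convex. The distributional Hessian of $w$ is the sum of the Alexandrov Hessian and of a nonnegative singular matrix measure $\Sigma$. For a symmetric matrix $N>-\Id$ and $b\in\R^d$, put
\begin{equation*}
\A_{N,b}=\L+\langle N,\nabla^2\rangle_{HS}-\langle b,\nabla\rangle .
\end{equation*}
The singular part of $\A_{N,b}w$ is $\langle\Id+N,\Sigma\rangle_{HS}\geq0$. By \eqref{logL} and Lemma \ref{matrix}(i), $\log\Lambda(w)$ is almost everywhere the infimum of $\A_{N,b}w+G(N)+\frac12|b|^2$ over a countable dense set of pairs $(N,b)$. Therefore $w\in\Sub_a(\R^d)$ if and only if, in the sense of distributions,
\begin{equation}\label{linear}
\A_{N,b}w\geq-a-G(N)-\tfrac12|b|^2\qquad\hbox{for all }N>-\Id,\ b\in\R^d.
\end{equation}

\quad Let $w\in\Sub_a(\R^d)$. By \eqref{logL}, $\L w\geq\frac12|\nabla w|^2-a$ as distributions. Testing against $\chi^2\gamma$, where $0\leq\chi\leq1$ is a cut-off function, gives
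\begin{equation*}
\frac12\int\chi^2|\nabla w|^2d\gamma\leq a+2\|\nabla\chi\|_\infty\Bigl(\int\chi^2|\nabla w|^2d\gamma\Bigr)^{1/2}.
\end{equation*}
Hence $\int|\nabla w|^2d\gamma\leq2a$. By Poincar\'e's inequality, $w\in L^2(\gamma)$ and its variance is at most $2a$.

\quad Convexity and \eqref{linear} pass to $L^2$ limits, which proves closedness. The maximum of $w_1$ and $w_2$ has the same first and second derivatives as $w_i$ at almost every point where it equals $w_i$. This proves stability under maxima.

\quad The adjoint of $\A_{N,b}$ in $L^2(\gamma)$ has polynomial coefficients. By cut-off, \eqref{linear} may therefore be tested against $\zeta\gamma$ for every nonnegative $\zeta\in C_b^\infty(\R^d)$, a class which $P_s$ preserves. We have
\begin{equation*}
\A_{N,b}P_s=P_s\,\A_{e^{-2s}N,\,e^{-s}b},\qquad G(e^{-2s}N)\leq G(N),
\end{equation*}
so $P_sw$ satisfies \eqref{linear}. As $\nabla^2P_sw\geq-e^{-2s}\Id$, it belongs to $\Sub_a(\R^d)$. Taking $N=0$ and $b=0$ gives $\L P_sw\geq-a$, whence $P_sw-w\geq-as$. Finally, taking $N$, $b$ and $\zeta$ which involve only the first $m$ coordinates gives \eqref{linear} for $\E(w|\F_m)$, and the convexity is preserved by integration in the other coordinates. \fin

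\quad We define $\Sub_a(X)$ as the closure of $\bigcup_n\Sub_a(H_n)$ in $L^2(\mu)$. By continuity, all the assertions of Lemma \ref{subfin} hold for $\Sub_a(X)$. We shall also use the following property.

\vskip 1mm
(M) {\it If an increasing sequence in $\Sub_a(X)$ has a finite limit on a set of positive measure, then it converges in $L^2(\mu)$ to an element of $\Sub_a(X)$.}
\vskip 1mm

Indeed, the variances are bounded, so by Chebyshev's inequality the means are bounded too. The sequence is thus bounded in $L^2(\mu)$, and monotone convergence applies.

\begin{proposition}\label{twosided}
Let $w\in\Sub_a(X)\cap\D_2^2(X)$ satisfy $\L w\leq L-a$, where $L>a$. Then \eqref{bounds} holds. The map $\Id+\nabla w$ is injective on a Borel set of full measure and sends $\Lambda(w)\mu$ to $\mu$.
\end{proposition}

{\bf Proof.} The function $w_n=\E(w|\F_n)$ lies in $\Sub_a(H_n)\cap\D_2^2(H_n)$, and $\L w_n=\E(\L w|\F_n)\leq L-a$. By \eqref{logL},
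\begin{equation*}
G(\nabla^2w_n)+\tfrac12|\nabla w_n|^2\leq\L w_n+a\leq L .
\end{equation*}
With Lemma \ref{matrix}(ii), this gives \eqref{bounds} for $w_n$. Along a subsequence, $\nabla w_n$, $\nabla^2w_n$ and $\L w_n$ converge almost everywhere, so \eqref{bounds} holds for $w$.

\quad The map $\Id+\nabla w_n$ is Lipschitz and strongly monotone on $H_n$, hence a bi-Lipschitz bijection. For $F\in C_b(X)$, the usual change of variables gives
\begin{equation*}
\int_XF(x+\nabla w_n(x))\,\Lambda(w_n)\,d\mu=\int_XF\,d\mu .
\end{equation*}
As $0\leq\Lambda(w_n)\leq e^L$ and $\det_2$ is continuous for the Hilbert-Schmidt norm, we may pass to the limit. Lastly, let $x,x'$ belong to the set where $\nabla w_n\ra\nabla w$, with $h=x-x'\in H$. In the limit we find
\begin{equation*}
\langle h+\nabla w(x)-\nabla w(x'),h\rangle\geq e^{-L-1}|h|^2 .
\end{equation*}
Two points with the same image differ by an element of $H$, so $\Id+\nabla w$ is injective on this set. \fin

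\subsection{Approximation from below}

\begin{lemma}\label{reservoir}
Let $\chi:\R^d\ra\R$ be continuous, bounded from below, and of at most quadratic growth. There is $u\in\Sub_a(\R^d)$ such that
\begin{equation}\label{below}
u(x)\leq\sup_y\bigl\{\chi(y)-\tfrac12|x-y|^2\bigr\}\quad\hbox{for all }x,
\end{equation}
and such that the closed set $C=\{y;\ \chi(y)\leq u(x)+\frac12|x-y|^2\hbox{ for all }x\}$ has $\gamma(C)\geq1-e^{-a}$.
\end{lemma}

{\bf Proof.} Add an isolated point $*$ to $\R^d$. We transport $e^{-a}\gamma+(1-e^{-a})\delta_*$ to $\gamma$ with the cost
\begin{equation*}
k(x,y)=\tfrac12|x-y|^2\quad(x\in\R^d),\qquad k(*,y)=\chi(y).
\end{equation*}
This cost is continuous, bounded from below, and dominated by a sum of integrable functions of each variable. By Kantorovich duality \cite[Theorem 5.10]{Villani}, there are a coupling $\Pi$ and functions $u_0>-\infty$ and $v<+\infty$ such that $v(y)-u_0(z)\leq k(z,y)$ everywhere, with equality $\Pi$-a.e. As $*$ has positive mass, $u_0(*)$ is finite, and we may suppose $u_0(*)=0$. Then $v\leq\chi$, with equality on a set of Gaussian measure at least $1-e^{-a}$.

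\quad Put $u(x)=\sup_y\{v(y)-\frac12|x-y|^2\}$. This function satisfies \eqref{below}, and $C\supset\{v=\chi\}$. The function $u+\frac12|x|^2$ is convex, and $u=u_0$ almost everywhere, so $u$ is finite everywhere. For $\Pi$-almost every $(x,y)$ with $x\neq*$, the supremum defining $u(x)$ is attained at $y$, hence $y=x+\nabla u(x)$. It follows that $\Id+\nabla u$ sends $\gamma$ to a measure $g\gamma$ with $g\leq e^a$. The finite dimensional equation \eqref{MA}, see \cite[Theorem 4.4]{McCann2}, reads $1=g(x+\nabla u)\Lambda(u)$. Thus $\Lambda(u)\geq e^{-a}$ almost everywhere. \fin

\begin{proposition}\label{stepone}
Let $\varphi$ be a potential of a coupling $\Gamma$ of $\nu_1,\nu_2\ll\mu$. For each $\eta\in\,]0,1[$ there is $u\in\Sub_a(X)$ such that $\nu_1(u\neq\varphi)\leq\eta+\omega_2(e^{-a})$.
\end{proposition}

{\bf Proof.} By Lusin's theorem there is a compact set $K$, with $\nu_1(K)\geq1-\eta$, on which $\varphi$ is finite and continuous. In particular $\mu(K)>0$. Set
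\begin{equation*}
\chi_n(y)=\min_{x\in K}\{\varphi(x)+c_n(x,y)\},\qquad \chi(y)=\min_{x\in K}\{\varphi(x)+c(x,y)\}.
\end{equation*}
Then $\chi_n\uparrow\chi$ everywhere. Indeed, if $x$ is a cluster point of minimizers for the $\chi_n(y)$, then $\varphi(x)+c_m(x,y)\leq\lim_n\chi_n(y)$ for every $m$.

\quad Apply Lemma \ref{reservoir} to $\chi_n$ on $H_n$, and call $u_n$ and $C_n$ the resulting function and set. By \eqref{below}, $u_n\leq\varphi$ at every point of $K$. Define $u=\sup_nu_n$ pointwise on $X$. Then $u\leq\varphi$ on $K$, and $u\in\Sub_a(X)$ by stability under maxima and (M).

\quad The set $C=\limsup_n\pi_n^{-1}(C_n)$ has $\mu(C)\geq1-e^{-a}$. If $y\in C$ and $x\in X$, then for infinitely many $n$
\begin{equation*}
\chi_n(y)\leq u_n(x)+c_n(x,y)\leq u(x)+c(x,y),
\end{equation*}
so $\chi(y)\leq u(x)+c(x,y)$. On the other hand, for $\Gamma$-almost every $(x,y)$ with $x\in K$, we have $\chi(y)=\varphi(x)+c(x,y)<+\infty$, because $x$ minimizes $\varphi+c(\cdot,y)$. Hence $u(x)=\varphi(x)$ for $\Gamma$-almost every $(x,y)\in K\times C$, and
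\begin{equation*}
\nu_1(u\neq\varphi)\leq\nu_1(X\setminus K)+\nu_2(X\setminus C)\leq\eta+\omega_2(e^{-a}).
\end{equation*}
\fin

\subsection{Approximation from above}

\begin{proposition}\label{steptwo}
Let $u\in\Sub_a(X)$ and $L>a$. There is $w\in\Sub_a(X)\cap\D_2^2(X)$ such that $\L w\leq L-a$ and $\mu(w\neq u)\leq a/L$.
\end{proposition}

{\bf Proof.} Put $t=L-a$. For fixed $s>0$, define
\begin{equation*}
v_0=u,\qquad v_{k+1}=\max(u,\,P_sv_k-st).
\end{equation*}
This is an increasing sequence in $\Sub_a(X)$. On the set $\{v_k>u\}$ we have $v_k=P_sv_{k-1}-st\leq P_sv_k-st$, and everywhere $P_sv_k-v_k\geq-as$. If $p$ is the measure of this set, then
\begin{equation*}
0=\int_X(P_sv_k-v_k)\,d\mu\geq st\,p-as\,(1-p),
\end{equation*}
that is, $p\leq a/L<1$. By (M), $v_k$ increases to a function $w^s\in\Sub_a(X)$, and $\mu(w^s>u)\leq a/L$. By construction, $w^s$ is the smallest $v\in L^2(\mu)$ such that
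\begin{equation}\label{major}
v\geq u,\qquad P_sv\leq v+st .
\end{equation}

\quad Iterating its own inequality, we see that $w^{s/2}$ satisfies \eqref{major}, so $w^s\leq w^{s/2}$. By (M) again, $w^s$ increases along $s=2^{-j}$ to a function $w\in\Sub_a(X)$, and $\mu(w\neq u)\leq a/L$. The function $w$ satisfies \eqref{major} for each $s=2^{-j}$, hence
\begin{equation*}
-a\leq\frac{P_sw-w}{s}\leq t,\qquad s=2^{-j},\ j\geq1.
\end{equation*}
By the spectral theorem, $w$ belongs to the domain of $\L$, and $\L w\leq t$. \fin

{\bf Proof of Theorem \ref{thB}.} Take $u$ from Proposition \ref{stepone}, with $\eta<\ee-\omega_1(a/L)-\omega_2(e^{-a})$, and then $w$ from Proposition \ref{steptwo}. We have $\nu_1(w\neq\varphi)\leq\nu_1(u\neq\varphi)+\omega_1(a/L)<\ee$. The other assertions are those of Proposition \ref{twosided}. \fin

{\bf Remark:} The choices of $L$ given in the introduction come from $\omega_i(r)\leq\delta r$ for densities bounded by $\delta$, and from $\omega_i(r)\leq(E+1)/\log(1/r)$ for entropies bounded by $E$. To see that the exponential growth is necessary, take $X=\R$, $\ee<1/2$, and the centered interval $I$ with $\gamma(I)=e^{-1/\ee}$. Let $\nu_1=(1-2\ee)\gamma+2\ee\,\gamma(\cdot\,|I)$ and $\nu_2=\gamma$. The entropies are at most $2$ and $\nu_1(I)\geq2\ee$, while \eqref{MA} gives $1+\varphi''\geq\ee\,e^{1/\ee}$ on $I$.

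\section{Monge-Amp\`ere equations on the Wiener space}

\quad In this section we write $\rho_1=e^{-V}$ and $\rho_2=e^{-W}$.

\subsection{Existence and uniqueness of the monotone map}

\begin{proposition}\label{graph}
Let $\Gamma$ be a monotone coupling of $\nu_1,\nu_2\ll\mu$, and $\varphi$ a potential of $\Gamma$. Then $\varphi\in\Dloc(\nu_1)$, and $\Gamma$ is induced by the almost everywhere invertible map $T=\Id+\nabla\varphi$. There is no other monotone coupling of $\nu_1$ and $\nu_2$.
\end{proposition}

{\bf Proof.} Theorem \ref{thB}, applied with $\ee\ra0$, gives $\varphi\in\Dloc(\nu_1)$. By Lemma \ref{grad}, $y=T(x)$ $\Gamma$-a.e. The coupling obtained by exchanging $x$ and $y$ is also monotone, so it has a potential by Theorem \ref{rock}. Hence $x=S(y)$ $\Gamma$-a.e. for some Borel map $S$, which is the inverse of $T$.

\quad Let $\Gamma'$ be another monotone coupling, with potential $\varphi'$ and defect $D'$. Lemma \ref{compare}, with $\delta=0$ and $r\ra+\infty$, shows that $D'=0$ $\Gamma$-a.e. Thus $\varphi'$ is also a potential of $\Gamma$, and both couplings are induced by $\Id+\nabla\varphi'$. \fin

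\quad Since $c$ is not continuous, monotonicity is in general lost under weak convergence. It is kept when the marginals converge strongly.

\begin{proposition}\label{closed}
Let $\Gamma_n$ be monotone couplings of $\nu_1^n,\nu_2^n\ll\mu$, and suppose that $\nu_i^n\ra\nu_i$ in total variation. Then $\Gamma_n$ converges weakly to a monotone coupling of $\nu_1$ and $\nu_2$.
\end{proposition}

{\bf Proof.} The sequence $\Gamma_n$ is tight, because its marginals converge. By the uniqueness in Proposition \ref{graph}, it is enough to show that the limit $\Gamma$ of a convergent subsequence is monotone. Let $\varphi_n$ be a potential of $\Gamma_n$ with median $0$ under $\nu_1^n$, and let $\psi_n,D_n$ be as in \eqref{defect}. We first check that
\begin{equation}\label{tight}
\lim_{r\ra+\infty}\ \sup_n\,\nu_1^n(|\varphi_n|>r)=0 .
\end{equation}
The densities of the $\nu_i^n$ are uniformly integrable. Given $\ee<1/4$, Theorem \ref{thB} therefore provides $w_n$ with $\nu_1^n(\varphi_n\neq w_n)<\ee$ and $|\nabla w_n|^2\leq2L$, where $L$ does not depend on $n$. Let $b_n=\int w_n\,d\mu$. By Poincar\'e's inequality and uniform integrability, there is $r$ such that $\nu_1^n(|\varphi_n-b_n|>r)<2\ee$ for all $n$. The median being $0$, this forces $|b_n|\leq r$, and \eqref{tight} follows.

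\quad Lemma \ref{compare} and \eqref{tight} now give, for each $\eta>0$,
\begin{equation}\label{cauchy}
\Gamma_k(D_l>\eta)\ra0\quad\hbox{as }k,l\ra+\infty .
\end{equation}
Fix $l$. Take compact sets $K_1\subset\{\varphi_l<+\infty\}$ and $K_2\subset\{\psi_l>-\infty\}$ on which $\varphi_l$ and $\psi_l$ are respectively continuous, and which omit from these two sets arbitrarily little mass for $\nu_1$ and $\nu_2$. The set $\{D_l\leq\eta\}\cap(K_1\times K_2)$ is closed. As the marginals converge in total variation, we obtain
\begin{equation*}
\Gamma(D_l\leq\eta)\geq\limsup_k\Gamma_k(D_l\leq\eta),
\end{equation*}
where $k$ runs along the convergent subsequence. By \eqref{cauchy}, $D_l\ra0$ in $\Gamma$-probability, hence $\Gamma$-a.e. along a subsequence. For a finite cyclic family $(x_i,y_i)$ in the set where this convergence holds, and $l$ large,
\begin{equation*}
\sum_i\bigl[c(x_i,y_i)-c(x_{i+1},y_i)\bigr]=\sum_i\bigl[D_l(x_i,y_i)-D_l(x_{i+1},y_i)\bigr]\leq\sum_iD_l(x_i,y_i)\ra0 .
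\end{equation*}
So this set is cyclically monotone. \fin

{\bf Proof of Theorem \ref{thA}(i).} Let $\nu_i^n=\E(\rho_i|\F_n)\mu$. These measures converge to $\nu_i$ in total variation. McCann's theorem \cite{McCann1} on $H_n$ gives a function $\varphi_n$ on $H_n$ such that $x\mapsto x+\nabla\varphi_n(\pi_nx)$ sends $\nu_1^n$ to $\nu_2^n$, and such that $\varphi_n$ is a potential of the induced coupling. Proposition \ref{closed} yields a monotone coupling $\Gamma$ of $\nu_1$ and $\nu_2$. By Theorem \ref{rock} and Proposition \ref{graph}, it is unique and induced by an invertible map.

\quad For optimality we use the truncation argument of \cite{ST}. Let $\varphi,\psi$ be as in \eqref{defect}, let $\tau_N$ be the truncation at the levels $\pm N$, and put $k_N(x,y)=\tau_N(\psi(y))-\tau_N(\varphi(x))$. Then $k_N\leq c$ everywhere, and $0\leq k_N\uparrow c$ $\Gamma$-a.e. For any coupling $\Gamma'$ of $\nu_1$ and $\nu_2$,
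\begin{equation*}
\int c\,d\Gamma=\lim_N\int k_N\,d\Gamma=\lim_N\int k_N\,d\Gamma'\leq\int c\,d\Gamma' .
\end{equation*}
If the two costs are finite and equal, Fatou's lemma applied to $c-k_N$ gives $D=0$ $\Gamma'$-a.e. Then $\Gamma'$ is monotone, so $\Gamma'=\Gamma$. \fin

{\bf Remark:} The solution constructed in \cite[Theorem 3.4]{FN} is, along a subsequence, an almost everywhere limit in $H$ of finite dimensional optimal maps. Its graph over the set of convergence is thus cyclically monotone. By (i) it is the optimal map, a point left open in \cite{FN}.

\subsection{The equation and its converse}

{\bf Proof of Theorem \ref{thA}(ii).} In view of Theorem \ref{rock}, Proposition \ref{graph} and \eqref{bounds}, only \eqref{MA} remains to be proved. Let $w$ be given by Theorem \ref{thB}, and let $T_w=\Id+\nabla w$ be injective on the Borel set $\Omega_w$ of full measure. Let $S$ be the inverse of $T$, and
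\begin{equation*}
E_0=\{x\in\Omega_w;\ \rho_1(x)>0,\ \varphi(x)=w(x),\ T(x)=T_w(x),\ S(T(x))=x\}.
\end{equation*}
Then $\nu_1(E_0)>1-\ee$. For a Borel set $E\subset E_0$, the set $T(E)=T_w(E)$ is Borel, as an injective image. We compute its $\nu_2$-measure first by means of $T$, and then by means of $(T_w)_\#(\Lambda(w)\mu)=\mu$:
\begin{equation*}
\int_E\rho_1\,d\mu=\nu_2(T(E))=\int_{T_w(E)}\rho_2\,d\mu=\int_E\rho_2(T)\,\Lambda(w)\,d\mu .
\end{equation*}
Since $\Lambda(w)=\Lambda(\varphi)$ a.e. on $E_0$, equation \eqref{MA} holds a.e. on $E_0$. We conclude by letting $\ee\ra0$. \fin

\begin{lemma}\label{area}
Let $\nu=\rho\mu$ be a probability measure, $\varphi\in\Dloc(\nu)$ and $T=\Id+\nabla\varphi$. Suppose that $\langle T(x)-T(x'),x-x'\rangle\geq0$ for all $x,x'$ in a set of full $\nu$-measure such that $x-x'\in H$. Then for every Borel function $F\geq0$,
\begin{equation}\label{areaineq}
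\int_{\{\rho>0\}}F(T)\,|\Lambda(\varphi)|\,d\mu\leq\int_XF\,d\mu .
\end{equation}
\end{lemma}

{\bf Proof.} Up to a $\mu$-null set, $\{\rho>0\}$ is a disjoint union $E=\bigcup_kE_k$ of Borel sets such that $T$ is monotone on $E$, and such that $\varphi=w_k$ and $T=\Id+\nabla w_k$ on $E_k$, with $w_k\in\D_2^2(X)$. The map $R_n=\Id+\pi_n\nabla\varphi$ sends $E\cap(x+H_n)$ into $x+H_n$ and is monotone there.

\quad On almost every fibre $x+H_n$, the functions $w_k$ are in $W^{2,2}_{\rm loc}$. Up to a null set, $E\cap(x+H_n)$ is therefore a countable union of sets on which $R_n$ is Lipschitz, with approximate differential $\Id+\pi_n\nabla^2\varphi\,\pi_n$. The inverse of a monotone relation is monotone, hence single valued outside a Lebesgue null set \cite{AA}. So almost every point of the fibre has at most one preimage. The area formula, integrated over the fibres, gives
\begin{equation*}
\int_EF(R_n)\,\bigl|\det_2(\Id+\pi_n\nabla^2\varphi\,\pi_n)\bigr|\,e^{\L_n\varphi-\frac12|\pi_n\nabla\varphi|^2}\,d\mu\leq\int_XF\,d\mu .
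\end{equation*}
If $F$ is bounded and continuous, \eqref{Ln} shows that the integrand converges in measure on $E$ to $F(T)|\Lambda(\varphi)|$. Fatou's lemma gives \eqref{areaineq} for such $F$. This is an inequality between two finite measures, so it extends to all Borel $F\geq0$. \fin

{\bf Proof of Theorem \ref{thA}(iii).} Cyclical monotonicity for two points is the hypothesis of Lemma \ref{area}. Taking $F={\bf 1}_B\,\rho_2$ and using \eqref{MA}, we get $\nu_1(T^{-1}(B))\leq\nu_2(B)$ for every Borel set $B$. Both sides are probability measures, so they are equal, and (i) applies. \fin

\quad The next statement may be viewed as a nonlinear form of the Feldman-H\'ajek criterion.

\begin{theorem}\label{char}
Let $\Gamma$ be a monotone coupling with first marginal $\nu_1\ll\mu$, and let $\varphi$ be a potential of $\Gamma$. The second marginal of $\Gamma$ is absolutely continuous if and only if
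\begin{equation*}
\varphi\in\Dloc(\nu_1)\quad\hbox{and}\quad\det_2(\Id+\nabla^2\varphi)\neq0\quad\nu_1\hbox{-a.e.}
\end{equation*}
\end{theorem}

{\bf Proof.} Necessity is contained in Theorem \ref{thA}(ii). Conversely, by Lemma \ref{grad} the coupling is induced by $T=\Id+\nabla\varphi$. If $\mu(B)=0$, then \eqref{areaineq} with $F={\bf 1}_B$ gives $\nu_1(T^{-1}(B))=0$. \fin

\subsection{Variation of the solutions}

\quad Put $J(A,B)=\frac12G(A)+\frac12G(B)-G\bigl(\frac{A+B}{2}\bigr)$. By \eqref{logL}, for two potentials $\varphi$ and $\varphi'$,
\begin{equation}\label{mid}
\Lambda\Bigl(\frac{\varphi+\varphi'}{2}\Bigr)=\sqrt{\Lambda(\varphi)\Lambda(\varphi')}\ e^{Q(\varphi,\varphi')},\qquad
Q(\varphi,\varphi')=\tfrac18|\nabla\varphi-\nabla\varphi'|^2+J(\nabla^2\varphi,\nabla^2\varphi').
\end{equation}
By Lemma \ref{matrix}(iii), $Q$ is nonnegative and controls the difference of the Hessians.

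\vskip 2mm
{\bf Proof of Theorem \ref{thA}(iv).} Let $\nu_i^n=\rho_i^n\mu$, let $T_n=\Id+\nabla\varphi_n$, and let $\Gamma_n$ be the induced coupling. The derivatives of $\varphi$ and $\varphi_n$ are both defined almost everywhere on $E_n=\{\rho_1>0,\ \rho_1^n>0\}$, and $\nu_1(E_n)\ra1$. All the limits of functions below are in $\nu_1$-probability.

\quad By Proposition \ref{closed}, $\Gamma_n\ra\Gamma$ weakly. Let $F$ be bounded and Borel. Approximate $F$ in $L^1(\nu_2)$, and $F\circ T$ in $L^1(\nu_1)$, by bounded continuous functions. As the marginals converge in total variation, we find $\int|F(y)-F(T(x))|\,d\Gamma_n\ra0$. Therefore
\begin{equation}\label{FTn}
F(T_n)\ra F(T)\quad\hbox{for every real Borel function }F.
\end{equation}
Furthermore
\begin{equation*}
\int_X\Bigl|1-\frac{\rho_2(T_n)}{\rho_2^n(T_n)}\Bigr|\,d\nu_1^n\leq\|\rho_2^n-\rho_2\|_{L^1(\mu)}\ra0 .
\end{equation*}
Hence $\rho_2^n(T_n)\ra\rho_2(T)>0$, and \eqref{MA} gives $\Lambda(\varphi_n)\ra\Lambda(\varphi)$.

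\quad Put $Q_n=Q(\varphi,\varphi_n)$ on $E_n$, and $Q_n=0$ elsewhere. The map $\bar T_n=\frac12(T+T_n)$ is monotone on $E_n$, up to a null set. Let $F\geq0$ be bounded, continuous, and a function of finitely many $e_j$. Lemma \ref{area}, applied to $\frac12(\varphi+\varphi_n)$ and $\nu_1(\cdot\,|E_n)$, gives with \eqref{mid}
\begin{equation*}
\int_XY_n\,e^{Q_n}\,d\nu_1\leq\int_XF\,d\mu,\qquad Y_n={\bf 1}_{E_n}\,F(\bar T_n)\,\frac{\sqrt{\Lambda(\varphi)\Lambda(\varphi_n)}}{\rho_1}.
\end{equation*}
By \eqref{FTn} for the functions $e_j$, and by \eqref{MA}, we have $Y_n\ra Y:=(F/\rho_2)(T)$. Since $\int Y\,d\nu_1\leq\int F\,d\mu$, the functions $\min(Y_n,Y)$ converge to $Y$ in $L^1(\nu_1)$. It follows that
\begin{equation*}
\limsup_n\int_X\frac{F}{\rho_2}(T)\,\min(e^{Q_n},2)\,d\nu_1\leq\int_XF\,d\mu .
\end{equation*}
The integrals on the left are linear forms in $F$, of norm at most $2$ on $L^1(\mu)$. The inequality thus extends to $F=\rho_2$, and then reads $\limsup_n\int\min(e^{Q_n},2)\,d\nu_1\leq1$. As $Q_n\geq0$, we conclude that $Q_n\ra0$.

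\quad By \eqref{mid} and Lemma \ref{matrix}(iii), $\nabla\varphi_n\ra\nabla\varphi$ in $H$ and $\nabla^2\varphi_n\ra\nabla^2\varphi$ in the Hilbert-Schmidt norm. Finally \eqref{logL} gives $\L\varphi_n\ra\L\varphi$. \fin

\quad In particular, the derivatives in \eqref{MA} are the limits of the Alexandrov derivatives of the finite dimensional potentials for $\E(\rho_1|\F_n)$ and $\E(\rho_2|\F_n)$. We end with an integral estimate, obtained by McCann's interpolation \cite{McCann2}, in which the entropies replace the right hand side of \eqref{FN}.

\begin{corollary}\label{entropy}
If $e^{-V}$ and $e^{-W}$ have finite entropy, then
\begin{equation*}
\int_X\Bigl[\frac14|\nabla\varphi|^2+\log\Bigl(1+\frac{\|\nabla^2\varphi\|_{HS}^2}{4+4\|\nabla^2\varphi\|_{HS}}\Bigr)\Bigr]e^{-V}d\mu\leq\Ent_\mu(e^{-V})+\Ent_\mu(e^{-W}).
\end{equation*}
\end{corollary}

{\bf Proof.} By \eqref{pot}, $\varphi/2$ is a potential of the coupling induced by $M=\Id+\frac12\nabla\varphi$. By Theorem \ref{char}, $M_\#\nu_1=e^{-U}\mu$ for some $U$. Equation \eqref{MA} for $M$ and for $T$, together with \eqref{mid}, gives
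\begin{equation*}
2U(M)-V-W(T)=2Q(0,\varphi)\qquad\nu_1\hbox{-a.e.}
\end{equation*}
Integrate this identity against $\nu_1$, and use $\int U(M)\,d\nu_1=-\Ent_\mu(e^{-U})\leq0$ and Lemma \ref{matrix}(iii). \fin

\section{Appendix}

\quad We prove here the two lemmas used above.

\begin{lemma}\label{matrix}
Let $A,B\geq-\Id$ be symmetric Hilbert-Schmidt operators.

{\rm (i)} In finite dimension, $-G(A)=\inf_{N>-\Id}\{\langle N,A\rangle_{HS}+G(N)\}$.

{\rm (ii)} $G(sA)\leq G(A)$ for $s\in[0,1]$. If $G(A)\leq L$, then $\|A\|_{HS}\leq2L+1$ and $\Id+A\geq e^{-L-1}\,\Id$.

{\rm (iii)} If $\Id+A$ and $\Id+B$ are invertible, and $r=\|B-A\|_{HS}/\|\Id+A\|_{op}$, then
\begin{equation*}
2J(A,B)\geq\log\Bigl(1+\frac{r^2}{4+4r}\Bigr).
\end{equation*}
\end{lemma}

{\bf Proof.} (i) With $M=\Id+N$, the quantity to be minimized is
\begin{equation*}
{\rm Trace}\,[M(\Id+A)]-d-\log\det M-{\rm Trace}\,A .
\end{equation*}
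If $\Id+A$ is invertible, the minimum is attained at $M=(\Id+A)^{-1}$ and equals $-G(A)$. Otherwise the infimum is $-\infty$.

(ii) We have $s\lambda-\log(1+s\lambda)=\lambda^2\int_0^s\frac{t\,dt}{1+t\lambda}$. This gives the monotonicity in $s$, and also $G(A)\geq\|A\|_{HS}^2/(2+2\|A\|_{HS})$, whence the first bound. Each eigenvalue satisfies $-\log(1+\lambda)\leq L-\lambda\leq L+1$, whence the second.

(iii) By the continuity of $\det_2$, it suffices to work in finite dimension. Let $\lambda_i>-1$ be the eigenvalues of $C=(\Id+A)^{-1/2}(B-A)(\Id+A)^{-1/2}$. The traces cancel in $J$, and
\begin{equation*}
2J(A,B)=\sum_i\log\frac{(1+\lambda_i/2)^2}{1+\lambda_i}=\sum_i\log\Bigl(1+\frac{\lambda_i^2}{4+4\lambda_i}\Bigr)\geq\log\Bigl(1+\frac{\|C\|_{HS}^2}{4+4\|C\|_{HS}}\Bigr).
\end{equation*}
It remains to note that $\|C\|_{HS}\geq r$. \fin

\begin{lemma}\label{limit}
Let $\{f_n\}$ be a sequence of real Borel functions on $X$ which is tight under a probability measure $\nu$. There are a Borel set $\Omega$ with $\nu(\Omega)=1$ and a Borel function $f:\Omega\ra\R$ such that
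\begin{equation*}
f(x)-f(x')\leq\limsup_n\,\bigl(f_n(x)-f_n(x')\bigr)\qquad\hbox{for all }x,x'\in\Omega .
\end{equation*}
\end{lemma}

{\bf Proof.} Let $\sigma$ be a probability measure on $\mathbb Q$ which charges every point. Apply the Banach-Saks theorem to the functions ${\bf 1}_{\{f_n(x)\leq r\}}$ in $L^2(\nu\otimes\sigma)$. After passing to a subsequence of $\{f_n\}$, there are integers $N_j\ra+\infty$ such that
\begin{equation*}
F(x,r)=\lim_j\frac1{N_j}\,\#\{n\leq N_j;\ f_n(x)\leq r\}
\end{equation*}
exists for all $r\in\mathbb Q$ and all $x$ in a Borel set $\Omega$ of full measure. The function $F(x,\cdot)$ is nondecreasing. By tightness and dominated convergence, its limits at $-\infty$ and $+\infty$ are $0$ and $1$ almost everywhere, and we may suppose that this holds on $\Omega$. Then $f(x)=\inf\{r\in\mathbb Q;\ F(x,r)\geq1/2\}$ is finite. If $b\in\mathbb Q$ and $f_n(x)-f_n(x')\leq b$ for large $n$, then $F(x,r+b)\geq F(x',r)$ for all $r$. Hence $f(x)\leq f(x')+b$. \fin

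\end{document}
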